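# Log-log blow-up on arbitrary compact subsets of codimension-two submanifolds for the cubic Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N\ge3$ and let $K$ be any nonempty compact subset of a smooth closed submanifold of codimension two in $\mathbb R^N$. We construct a Schwartz solution of the focusing cubic nonlinear Schrödinger equation that blows up exactly on $K$, at the log-log rate. No symmetry is assumed. In $\mathbb R^3$, every smooth knot or link, and every Cantor subset of one, is a blow-up set. The main new tool is a linear theory around the planar log-log solution.

## 1. Introduction

We study
$$
\mathrm{NLS}(u):=i\partial_tu+\Delta u+|u|^2u=0\qquad\text{on }\mathbb R^N. \tag{1.1}
$$
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ on $\mathbb R^2$. For $N=2$, Merle and Raphaël [MR1–MR5] showed that there are solutions that blow up as $t\uparrow0$ like $\lambda^{-1}Q(x/\lambda)e^{i\gamma}$, where
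$$
\lambda(t)=(1+o(1))\Big(\frac{2\pi|t|}{\log|\log|t||}\Big)^{1/2}. \tag{1.2}
$$
For $N\ge3$ the equation is mass-supercritical. We ask which sets can carry a singularity.

**Previous results.** Raphaël [Ra] and Raphaël–Szeftel [RS1] constructed radial solutions of the quintic equation that blow up on a sphere. For (1.1), Holmer–Roudenko [HR] ($N=3$) and Zwiers [Zw] ($N\ge3$) constructed cylindrically symmetric solutions that blow up on a round sphere of codimension two. Godet [Go] treated rotationally symmetric surfaces.

Other constructions for the conservative equation give finite blow-up sets. These include self-similar solutions [MRS1, DS], collapsing rings [MRS2, HPR], and multi-point blow-up [Me, Fa, Li]. To my knowledge, every previously known infinite blow-up set comes from a symmetry that removes the variables along the set. The rings are conjectured to be unstable once that symmetry is dropped; see [DS].

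General compact blow-up sets are known when blow-up is driven by an ODE, as for wave equations [KV] or the non-conservative equation $u_t=i\Delta u+|u|^\alpha u$ [CHM]. That mechanism is absent from (1.1).

**The result.** Let $\Sigma\subset\mathbb R^N$ be a compact embedded $C^\infty$ submanifold of codimension two, without boundary. It need not be connected or orientable. Write $d(X)=\operatorname{dist}(X,\Sigma)$. Fix $r_0>0$ so that $\{d<4r_0\}$ is a tubular neighbourhood, with nearest-point projection $\sigma(X)$. Let $\pi_\sigma$ be the orthogonal projection onto the normal plane at $\sigma$.

**Theorem.** *Let $N\geq3$ and let $K\subset\Sigma$ be nonempty and compact. There are $t_1<0$, a solution $u\in C^\infty([t_1,0);\mathcal S(\mathbb R^N))$ of (1.1), a phase $\gamma(t)$, and a scale $\lambda(t)$ satisfying (1.2), with the following properties as $t\uparrow0$.*

*(a) $u$ extends smoothly to $([t_1,0]\times\mathbb R^N)\setminus(\{0\}\times K)$.*

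*(b) $\lambda\|u(t)\|_{L^\infty}\to Q(0)$. Uniformly for $\sigma\in K$ and bounded $Y\in\mathbb R^N$,*
$$\lambda e^{-i\gamma}u(t,\sigma+\lambda Y)\to Q(|\pi_\sigma Y|).$$
*Thus the blow-up set is exactly $K$.*

*(c) $u^*:=u(0)$ belongs to $L^2$, and*
$$u(t)-\mathbf 1_{\{d<r_0,\ \sigma\in K\}}\lambda^{-1}Q(d/\lambda)e^{i\gamma}\to u^*\quad\text{in }L^2.$$
*Moreover, with $\mathcal H^{N-2}$ denoting Hausdorff measure,*
$$
|u(t)|^2dX\rightharpoonup\|Q\|_{L^2}^2\,\mathcal H^{N-2}|_K+|u^*|^2dX,\qquad 
\lambda^2\|\nabla u(t)\|_{L^2}^2\to\|Q\|_{L^2}^2\,\mathcal H^{N-2}(K).
$$

Taking $K=\Sigma$ gives blow-up on every smooth closed embedded curve in $\mathbb R^3$. Every compact subset of $\mathbb R^{N-2}\times\{0\}$ lies in some $\Sigma$, so **every number in $[0,N-2]$ is the Hausdorff dimension of a blow-up set of (1.1)**.

The results we quote are stated in §2.1. One is the planar Spectral Property, whose published proof [FMR] is numerically assisted. It also underlies the planar log-log theory and [HR, Zw]. We use no other numerical input, and we make no stability claim.

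**Outline.** We place a planar log-log solution $v$ in each normal plane of $\Sigma$ and delay its blow-up off $K$, an idea taken from the ODE-type constructions [KV, CHM]. There are then three main steps.

1. We invert the planar linearization at $v$, losing only a small power of $|t|$ (§§3–4). The key is a conserved quadratic form at the soliton that is coercive at the level of $\dot H^1$.
2. Curvature and tangential derivatives are small by scaling, but they lose derivatives. We solve exactly an equation in which these terms are smoothed at a time-dependent scale. This leads to an approximate solution with error $O(|t|^\infty)$ (§5).
3. We correct this error backwards in time (§6). The transverse instability of the filament is harmless because each tangential frequency spends only a short time in the unstable range.

**Notation.** Throughout, $t<0$ and $\tau=|t|$. Put
$$f(z)=|z|^2z,\qquad f'(z)w=2|z|^2w+z^2\bar w,\qquad \mathcal L_Uw=iw_t+\Delta w+f'(U)w.$$
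All spaces and operators are real-linear. We write $\|\cdot\|$ for the $L^2$ norm, $\langle g,h\rangle=\operatorname{Re}\int g\bar h$, $\omega(g,h)=\langle ig,h\rangle$, and $\Lambda=1+y\cdot\nabla$.

The relation $A\lessapprox B$ means $A\le C_\epsilon\tau^{-\epsilon}B$ for every $\epsilon>0$. The symbol $O(b^\infty)$ means $O(b^n)$ for every $n$, and $O_{\mathcal S}$ refers to every Schwartz seminorm. We fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

If $\mathcal L_Uz=F$, then in any dimension
$$
\frac d{dt}\Big(\|\nabla z\|^2-\langle f'(U)z,z\rangle\Big)
=-\langle(\partial_tf'(U))z,z\rangle-2\langle\nabla z,i\nabla F\rangle+2\langle f'(U)z,iF\rangle. \tag{1.3}
$$
Calculations for linear equations are justified by approximating the data and sources by Schwartz functions.

## 2. The planar log-log solution

### 2.1. Quoted results

Let $V=f'(Q)$ and $L=-\Delta+1-V$. Thus $L$ acts on real parts as $L_+=-\Delta+1-3Q^2$ and on imaginary parts as $L_-=-\Delta+1-Q^2$.

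**(F1)** [We, Kw]. On radial functions, $L_+$ is invertible from $H^2$ to $L^2$ and from $\mathcal S$ to $\mathcal S$. Put $\rho=L_+^{-1}(|y|^2Q/4)$. The space
$$X_0=\operatorname{span}_{\mathbb R}\{iQ,\ \Lambda Q,\ i|y|^2Q,\ \rho,\ \partial_jQ,\ iy_jQ\ (j=1,2)\}$$
is invariant under $iL$, and $\omega$ is nondegenerate on it. Let $Y_0$ be its $\omega$-orthogonal complement. Then
$$\langle L\eta,\eta\rangle\gtrsim\|\eta\|_{H^1}^2\qquad(\eta\in Y_0\cap H^1).$$
The projection $\Pi_0$ onto $Y_0$ along $X_0$ commutes with $iL$.

**(F2)** The Spectral Property [MR3, FMR]. Let $\eta=\eta_1+i\eta_2\in H^1$, with $\eta_1\perp Q,\Lambda Q,y_jQ$ and $\eta_2\perp\Lambda Q,\Lambda^2Q,\partial_jQ$. Then
$$
H(\eta):=\|\nabla\eta\|^2+\int Q\,(y\cdot\nabla Q)(3\eta_1^2+\eta_2^2)\gtrsim\|\nabla\eta\|^2+\int|\eta|^2e^{-|y|}.
$$
Note that $H(\eta)=\langle\Lambda\eta,L\eta\rangle$ for all Schwartz $\eta$.

**(F3)** The log-log regime [MR1–MR5]. The pointwise estimates below are also given in bootstrap form in [PR, CR, Fa]. Take the planar solution whose initial datum is a multiple of $Q$ with coefficient slightly larger than $1$. It is radial and smooth, and has negative energy. After a time translation it is a solution $v\in C([t_*,0);H^\infty(\mathbb R^2))$ of the form
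$$v(t,x)=\lambda^{-1}e^{i\gamma}q(s,x/\lambda),\qquad q=\widetilde Q_b+\varepsilon,\qquad ds/dt=\lambda^{-2}.$$
The parameters are $C^1$, (1.2) holds, $b$ is comparable to $1/\log|\log\tau|$, and for some $c>0$,
$$
\|\nabla\varepsilon\|+|\lambda_s/\lambda+b|+|b_s|+|\gamma_s-1|\le e^{-c/b}. \tag{2.1}
$$
The profile is $\widetilde Q_b=\widetilde P_be^{-ib|y|^2/4}$, with $\widetilde P_b$ real and radial. It satisfies
$$
\|e^{c|y|}(\widetilde Q_b-Q)\|_{C^2}\to0,\qquad
\big\|\Delta\widetilde P_b-\widetilde P_b+\tfrac{b^2}4|y|^2\widetilde P_b+\widetilde P_b^3\big\|\le e^{-c/b}.
$$
Finally, $v-\lambda^{-1}e^{i\gamma}Q(\cdot/\lambda)$ converges in $L^2$ as $t\uparrow0$.

We move $t_*$ towards $0$ when needed. In particular, $b$ is small and $\lambda$ is decreasing.

### 2.2. Higher derivatives

By (F1), the equation
$$\Delta P-P+\tfrac\beta4|y|^2P+P^3=0 \tag{2.2}$$
has a formal solution $Q+\beta\rho+\cdots$ with real radial Schwartz coefficients. Borel's lemma gives a smooth map $\beta\mapsto P\in\mathcal S$ that solves (2.2) to infinite order at $\beta=0$. Set $\beta=b^2$ and $Q_b=Pe^{-ib|y|^2/4}$.

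**Lemma 2.1.** *For every $k$,*
$$\|q-Q_b\|_{L^\infty}+\|\nabla(q-Q_b)\|_{H^k}=O(b^\infty),\qquad \langle y\rangle^{1/2}|q|\lesssim1.$$
*For every scaled derivative $D=\tau^{j+|\alpha|/2}\partial_t^j\partial_x^\alpha$,*
$$
\|Dv\|\lessapprox1,\qquad\|Dv\|_{L^\infty}+\|Dv\|_{H^1}\lessapprox\tau^{-1/2},\qquad|x||v|^2\lessapprox\tau^{-1/2}. \tag{2.3}
$$

*Proof.* The difference $h=\widetilde P_b-P$ satisfies
$$\|L_+h\|\le o(1)\|h\|+b^2\||y|^2h\|+O(b^\infty).$$
Uniform rapid decay gives $\||y|^2h\|\le b^{-1}\|h\|+O(b^\infty)$. Hence $\|h\|_{H^2}=O(b^\infty)$, and (2.1) yields $\|\nabla(q-Q_b)\|=O(b^\infty)$.

We next show $\|q\|_{H^k}\lesssim b^{-C_k}$ for $k\ge2$, using a modified energy as in [RS1, PTV]. Define $t^{(0)}=t_*$ and $t^{(j+1)}=t^{(j)}+\lambda_j^2$, where $\lambda_j,b_j$ are the values of $\lambda,b$ at $t^{(j)}$. The solution
$$g(s,y)=\lambda_jv(t^{(j)}+\lambda_j^2s,\lambda_jy),\qquad 0\le s\le1,$$
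is bounded in $H^1$, uniformly in $j$. Put
$$I_j=\sum_{|\alpha|=k-1}\|\nabla\partial^\alpha g(0)\|^2,\qquad \Xi=(1+I_j)^{1/2}.$$
Strichartz estimates, persistence of regularity and interpolation give
$$
\|\nabla^lg\|_{L^4_{s,y}}\lesssim \Xi^{\frac{(l-1)_+}{k-1}}\quad(l\le k),\qquad
\|\nabla^lg\|_{L^\infty_sL^6_y}\lesssim \Xi^{\frac{(l-1/3)_+}{k-1}}\quad(l\le k-1).
$$

Apply (1.3) with $U=g$ and $z=\partial^\alpha g$, where $|\alpha|=k-1$, and eliminate $g_s$ using the equation. The right side consists of two kinds of terms:

- quartic terms with $2k$ derivatives, at most $k$ on each factor, and at least three differentiated factors;
- sextic terms with $2k-2$ derivatives, at most $k-1$ on each factor.

Their integrals are $O(\Xi^{2-2c_k})$ for some $c_k>0$. The same bound holds for $|\langle f'(g)z,z\rangle|\lesssim\|z\|_{L^4}^2$. Since $(\lambda_{j+1}/\lambda_j)^{2k}\le1-b_j$, we obtain
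$$I_{j+1}\le(1-b_j)I_j+C(1+I_j)^{1-c_k}.$$
As $b_j\lesssim b_l$ for $l\le j$, this gives $I_j\lesssim b_j^{-1/c_k}$.

Interpolating these bounds with $\|q-Q_b\|\lesssim1$ and $\|\nabla(q-Q_b)\|=O(b^\infty)$ proves the first assertion. In particular, $q$ is bounded in every $H^k$. The remaining assertions follow from the radial Sobolev inequality, scaling and the equation. ∎

## 3. Two quadratic forms at the soliton

On $\mathbb R^2$, define
$$
\|\eta\|_{\rm loc}=\|\langle y\rangle^{-2}\eta\|,\qquad
\|\eta\|_*=\|\eta\|_{\rm loc}+\|\nabla\eta\|_{\rm loc},\qquad
\|\eta\|_{\mathfrak h}^2=\|\nabla\eta\|^2+\|\eta\|_{\rm loc}^2.
$$
The logarithmic Hardy inequality, followed by Sobolev embedding on dyadic annuli, gives
$$
\Big\|\frac{\eta}{\langle y\rangle\log(2+|y|)}\Big\|+\|\langle y\rangle^{-1/2}\eta\|_{L^6}
\lesssim\|\nabla\eta\|+\|\eta\|_{L^2(|y|\le1)}\lesssim\|\eta\|_{\mathfrak h}. \tag{3.1}
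$$
By the *frozen flow* we mean $\eta_s=-iL\eta$ on $Y_0\cap H^1$. It conserves $\langle L\eta,\eta\rangle$, so its orbits are bounded in $H^1$ for all $s\in\mathbb R$. We use the same letter for a quadratic form and its symmetric bilinear form.

The first lemma is a localized linear version of the Merle–Raphaël virial estimate.

**Lemma 3.1.** *There is $c_0>0$ such that, for every $\delta>0$, there is a quadratic form $M_\delta$ satisfying*
$$|M_\delta(\eta,\eta')|\le C_\delta\|\eta\|_*\|\eta'\|_{\rm loc}$$
*and, along the frozen flow,*
$$\frac d{ds}M_\delta(\eta)\ge c_0\|\eta\|_*^2-\delta\|\eta\|_{\mathfrak h}^2.$$

*Proof.* For $\eta\in Y_0$, put $\tilde\eta=\eta+a_1iQ+a_2\Lambda Q$. Choose $a_1,a_2$ so that $\tilde\eta_1\perp\Lambda Q$ and $\tilde\eta_2\perp\Lambda^2Q$. This is possible because $\langle Q,\Lambda^2Q\rangle=-\|\Lambda Q\|^2\ne0$.

Since $\langle Q,\Lambda Q\rangle=0$, the function $\tilde\eta$ satisfies all the conditions in (F2). Also $\eta=\Pi_0\tilde\eta$, so each of the three norms of $\eta$ is comparable to that of $\tilde\eta$. The identities $L_-Q=0$ and $L_+\Lambda Q=-2Q$ give
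$$\tilde\eta_s=-iL\tilde\eta+c_1iQ+c_2\Lambda Q,\qquad|c_1|+|c_2|\lesssim\|\eta\|_{\rm loc}.$$

Let $r=|y|$ and $\varphi=\chi(n^{-1}\log\log r)$, extended by $1$ for $r\le e$. Put $\Lambda_n=\varphi\Lambda\varphi$ and
$$M(\eta)=-\tfrac12\langle i\Lambda_n\tilde\eta,\tilde\eta\rangle.$$
The bilinear bound holds because $\varphi$ has compact support. Moreover,
$$
\frac{dM}{ds}=\langle\Lambda_n\tilde\eta,L\tilde\eta\rangle-\langle\tilde\eta,i\Lambda_n(c_1iQ+c_2\Lambda Q)\rangle.
$$
The last term vanishes if $\Lambda_n$ is replaced by $\Lambda$. It is therefore $o(1)\|\eta\|_{\mathfrak h}^2$ as $n\to\infty$. The first term equals
$$
\int\varphi^2|\nabla\tilde\eta|^2+\int r\partial_r(\varphi^2)|\partial_r\tilde\eta|^2-\frac14\int\Delta\operatorname{div}(\varphi^2y)|\tilde\eta|^2+\int\varphi^2Q(y\cdot\nabla Q)(3\tilde\eta_1^2+\tilde\eta_2^2).
$$
For $j\geq1$ we have $|(r\partial_r)^j\varphi|\lesssim n^{-1}(\log r)^{-j}$, and $\Delta=r^{-2}(r\partial_r)^2$ on radial functions. By (3.1), the displayed expression is $H(\varphi\tilde\eta)+o(1)\|\eta\|_{\mathfrak h}^2$.

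The function $\varphi\tilde\eta$ satisfies the conditions in (F2) up to errors $o(1)\|\eta\|_{\mathfrak h}$. Hence $H(\varphi\tilde\eta)\ge c_0\|\eta\|_*^2-o(1)\|\eta\|_{\mathfrak h}^2$, with $c_0$ independent of $n$. Take $n$ large. ∎

The conserved energy $\langle L\eta,\eta\rangle$ contains $\|\eta\|^2$, which does not decay under rescaling. We remove that term by subtracting a second conserved form.

**Lemma 3.2.** *The frozen flow conserves a quadratic form*
$$\Phi(\eta)=\|\nabla\eta\|^2+\Phi_1(\eta),\qquad|\Phi_1(\eta,\eta')|\lesssim\|\eta\|_{\rm loc}\|\eta'\|_{\rm loc},$$
*which is comparable to $\|\eta\|_{\mathfrak h}^2$ on $Y_0\cap H^1$.*

*Proof. Construction.* For $\nu\ge0$, the bilinear form $\langle L\zeta,\zeta'\rangle-\nu\langle i\zeta,\zeta'\rangle$ is coercive on $Y_0\cap H^1$, uniformly in $\nu$. Given $\eta\in Y_0\cap L^2$, the Lax–Milgram theorem gives $\zeta\in Y_0\cap H^1$ with $(\nu+iL)\zeta-\eta\in X_0$. This difference is also $\omega$-orthogonal to $X_0$, so it vanishes. Thus $R_\nu=(\nu+iL)^{-1}$ exists on $Y_0$, and $\|R_\nu\eta\|_{H^1}\lesssim\|\eta\|$.

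Consider the Fourier multipliers
$$R_\nu^0=(\nu+i(1-\Delta))^{-1},\qquad m_\nu=\frac{1-\Delta}{\nu^2+(1-\Delta)^2}.$$
Their symbols and all derivatives of their symbols are $O(\langle\nu\rangle^{-1})$. They therefore have norm $O(\langle\nu\rangle^{-1})$ with respect to $\|\cdot\|_{\rm loc}$. The resolvent identity
$$R_\nu\eta=\Pi_0R_\nu^0\eta+R_\nu\Pi_0(iVR_\nu^0\eta)$$
then gives $\|R_\nu\eta\|_{\rm loc}\lesssim\langle\nu\rangle^{-1}\|\eta\|_{\rm loc}$.

We also have $R_\nu\eta=R_\nu^0(\eta+g)$, where $g=iVR_\nu\eta$ satisfies $\|\langle y\rangle^2g\|\lesssim\langle\nu\rangle^{-1}\|\eta\|_{\rm loc}$. Consequently,
$$
\begin{aligned}
\langle LR_\nu\eta,R_\nu\eta\rangle&=\langle m_\nu(\eta+g),\eta+g\rangle-\langle VR_\nu\eta,R_\nu\eta\rangle\\
&=\langle m_\nu\eta,\eta\rangle+O(\langle\nu\rangle^{-2})\|\eta\|_{\rm loc}^2.
\end{aligned}
$$
Since $\frac2\pi\int_0^\infty m_\nu\,d\nu=1$, the form
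$$\Phi(\eta)=\langle L\eta,\eta\rangle-\frac2\pi\int_0^\infty\langle LR_\nu\eta,R_\nu\eta\rangle\,d\nu$$
has the stated structure. It is conserved because $R_\nu$ commutes with the flow.

*Coercivity.* We have $\|\eta\|_{\mathfrak h}^2\le\Phi+C\|\eta\|_{\rm loc}^2$. For a fixed small $\delta$, Lemma 3.1 shows that $M=M_\delta(\eta(s))$ satisfies
$$M_s\ge c\|\eta\|_{\mathfrak h}^2-C\Phi\ge c'|M|-C\Phi. \tag{3.2}$$
Here $\Phi$ is constant and $M$ is bounded on $\mathbb R$.

Suppose $c'|M|>C\Phi$ at some time. By (3.2), $M$ is then unbounded forwards if $M\ge0$ at that time, and backwards if $M\le0$. This is impossible, so $c'|M|\le C\Phi$ always. Integrating (3.2) gives
$$\int_0^1\|\eta(s)\|_{\mathfrak h}^2\,ds\lesssim\Phi.$$
The equation directly gives $|\frac d{ds}\|\eta\|_{\mathfrak h}^2|\lesssim\|\eta\|_{\mathfrak h}^2$. Hence $\|\eta(0)\|_{\mathfrak h}^2\lesssim\Phi$. ∎

## 4. Linearization at the log-log solution

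### 4.1. Separating eight modes

Write $w=\lambda^{-1}e^{i\gamma}W(s,x/\lambda)$ and $F=\lambda^{-3}e^{i\gamma}\widetilde F(s,x/\lambda)$. Then $\mathcal L_vw=F$ becomes
$$
W_s=\mathcal GW-i\widetilde F,\qquad\mathcal G=\frac{\lambda_s}\lambda\Lambda+i(\Delta-\gamma_s+f'(q)). \tag{4.1}
$$
The operator $\mathcal G$ is antisymmetric for $\omega$.

Let $L_+^\beta=-\Delta+1-\frac\beta4|y|^2-3P^2$ and $L_-^\beta=-\Delta+1-\frac\beta4|y|^2-P^2$. Differentiate (2.2) with respect to scaling, translation and $\beta$, and use the product rule. Modulo $O_{\mathcal S}(b^\infty)$, this gives
$$
\begin{aligned}
&L_-^\beta P=0,&&L_-^\beta(|y|^2P)=-4\Lambda P,&&L_-^\beta(y_jP)=-2\partial_jP,\\
&L_+^\beta\Lambda P=-2P+\beta|y|^2P,\quad&&L_+^\beta\partial_\beta P=\tfrac14|y|^2P,\quad&&L_+^\beta\partial_jP=\tfrac\beta2y_jP.
\end{aligned}
$$
Define
$$(E_1,\dots,E_8)=e^{-ib|y|^2/4}\big(iP,\ b\Lambda P,\ ib^2|y|^2P,\ b^3\partial_\beta P,\ \partial_1P,\ \partial_2P,\ iby_1P,\ iby_2P\big).$$
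Conjugation by $e^{-ib|y|^2/4}$ turns $\Delta+ib\Lambda$ into $\Delta+b^2|y|^2/4$. By (2.1) and Lemma 2.1, the operator $b^{-1}(\mathcal G-\partial_s)$ therefore acts, modulo $O_{\mathcal S}(b^\infty)$, as
$$
\begin{gathered}
E_1\mapsto0,\qquad E_2\mapsto2E_1-E_3,\qquad E_3\mapsto-4E_2,\qquad E_4\mapsto-\tfrac14E_3,\\
E_{4+j}\mapsto-\tfrac12E_{6+j},\qquad E_{6+j}\mapsto-2E_{4+j}\qquad(j=1,2).
\end{gathered}\tag{4.2}
$$
Call this constant matrix $B$. Its eigenvalues are $2,1,1,0,0,-1,-1,-2$.

Let $\Pi_b$ be the projection along $\operatorname{span}\{E_j\}$ onto its $\omega$-orthogonal complement. After removing the prefactors $b^k$, the $E_j$ lie within $O_{\mathcal S}(b)$ of the basis of $X_0$. Thus $\Pi_b-\Pi_0$ has an $O_{\mathcal S}(b)$ kernel. Decompose
$$W=\sum_ja_jE_j+\eta,\qquad\eta=\Pi_bW,\qquad|a|\lesssim b^{-3}\|W\|_{\rm loc}.$$
Differentiating $\omega(\eta,E_j)=0$ and using (4.2), we obtain
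$$\omega(\eta_s-\mathcal G\eta,E_j)=\omega(\eta,(\mathcal G-\partial_s)E_j)=O(b^\infty)\|\eta\|_{\rm loc}.$$
Applying $1-\Pi_b$ and $\Pi_b$ to (4.1) now yields
$$
\begin{aligned}
|a_s-bBa|&\lesssim b^2(|a|+\|\eta\|_{\rm loc})+b^{-3}\|\widetilde F\|_{\rm loc},\\
\eta_s&=\mathcal G\eta-i\widetilde F+O_{\mathcal S}\big(b^2(|a|+\|\eta\|_{\rm loc})+\|\widetilde F\|_{\rm loc}\big).
\end{aligned}\tag{4.3}
$$

### 4.2. A right inverse

Fix $\kappa=1/100$, and put
$$\|w\|_{(m)}=\sum_{2j+|\alpha|\le m}\tau^{j+|\alpha|/2}\|\partial_t^j\partial_x^\alpha w(t)\|_{H^1(\mathbb R^2)},\qquad
[F]_m=\sup_{t_0\le t<0}\tau^{1+\kappa}\|F\|_{(m)}.$$

**Proposition 4.1.** *For each $t_0\in[t_*,0)$ there is a real-linear operator $G$, defined on those $F\in C([t_0,0);H^\infty)$ with $[F]_0<\infty$, such that*
$$GF\in C([t_0,0);H^\infty),\qquad\mathcal L_vGF=F,\qquad\|GF\|_{H^1}\le C\tau^{-2\kappa}[F]_0.$$
*The constant $C$ is independent of $t_0$, and $G$ commutes with $O(2)$. For every $m$, we also have $\|GF\|_{(m)}\lessapprox\tau^{-2\kappa}[F]_m$.*

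*Proof. Step 1: decay of the radiation.* Set
$$\zeta=\Pi_0\eta=\eta+O_{\mathcal S}(b\|\eta\|_{\rm loc}),\qquad
\mathsf r=b^2(|a|+\|\eta\|_{\mathfrak h})+b^{-3}\|\widetilde F\|_{\mathfrak h}.$$
We have
$$\|(f'(Q_b)-V)\eta\|_{\mathfrak h}\lesssim b\|\eta\|_*,\qquad\|(f'(q)-f'(Q_b))\eta\|_{\mathfrak h}=O(b^\infty)\|\eta\|_{\mathfrak h}.$$
In the second bound, the only term not immediately controlled by $\|q-Q_b\|_{L^\infty}$ is at most a constant times
$$\|\langle y\rangle^{1/2}q\|_{L^\infty}\|\nabla(q-Q_b)\|_{L^3}\|\langle y\rangle^{-1/2}\eta\|_{L^6}.$$
Lemma 2.1 and (3.1) control this product. Applying $\Pi_0$ to (4.3) therefore gives
$$
\zeta_s=-iL\zeta+\frac{\lambda_s}\lambda\Lambda\zeta+h,\qquad\|h\|_{\mathfrak h}\lesssim b\|\zeta\|_*+\mathsf r.
$$

Extend $\Phi_1$ and $M_\delta$ off $Y_0$ by composition with $\Pi_0$. Note that $\langle\nabla\zeta,\nabla\Lambda\zeta\rangle=\|\nabla\zeta\|^2$ and $\|\Lambda\zeta\|_{\rm loc}\lesssim\|\zeta\|_{\mathfrak h}$. Lemmas 3.1 and 3.2 give
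$$
\begin{aligned}
\frac d{ds}\Phi(\zeta)&\le-2b\Phi(\zeta)+C(b\|\zeta\|_*+\mathsf r)\|\zeta\|_{\mathfrak h},\\
\frac d{ds}\big(bM_\delta(\zeta)\big)&\ge c_0b\|\zeta\|_*^2-(\delta b+C_\delta b^2)\|\zeta\|_{\mathfrak h}^2-C_\delta b\,\mathsf r\|\zeta\|_{\mathfrak h}.
\end{aligned}
$$
Choose $C_1$ large, then $\delta$ small, and then $t_*$ close to $0$. The form $\mathcal F=\Phi-C_1bM_\delta$ is comparable to $\|\eta\|_{\mathfrak h}^2$, and Young's inequality gives
$$\frac d{ds}\mathcal F^{1/2}\le-(1-\kappa)b\,\mathcal F^{1/2}+C\mathsf r. \tag{4.4}$$

*Step 2: choice of data.* Split $a=a^++a^-$ according to the nonnegative and negative eigenvalues of $B$. In suitable fixed Euclidean norms,
$$\frac d{ds}|a^-|\le-(1-\kappa)b|a^-|+C\mathsf r,\qquad\frac d{ds}|a^+|\ge-\kappa b|a^+|-C\mathsf r. \tag{4.5}$$
Put $\theta=1-3\kappa$. Scaling and the embeddings $H^1\subset L^r$ for $2\le r<\infty$ give $\|\widetilde F\|_{\mathfrak h}\lessapprox\lambda^3\|F\|_{H^1}$. Thus
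$$b^{-4}\|\widetilde F\|_{\mathfrak h}\lesssim\lambda^\theta[F]_0.$$

Let $s_0=s(t_0)$. Consider a solution on $[s_0,s_1]$ with
$$\eta(s_0)=0,\qquad a^-(s_0)=0,\qquad a^+(s_1)=0.$$
Put $\mathcal N=\sup\lambda^{-\theta}(|a|+\|\eta\|_{\mathfrak h})$. Integrate (4.4) and the first inequality of (4.5) forwards, and the second backwards. Since $-\lambda_s/\lambda=b(1+o(1))$ and $\kappa<\theta<1-\kappa$, we get $\mathcal N\lesssim(\sup b)\mathcal N+[F]_0$. Hence
$$|a|+\|\eta\|_{\mathfrak h}\lesssim\lambda^\theta[F]_0, \tag{4.6}$$
uniformly in $s_0$ and $s_1$.

With the first two boundary conditions fixed, $a^+(s_0)\mapsto a^+(s_1)$ is an affine map of $\mathbb R^5$. Its linear part is injective by (4.6), so the boundary problem has a solution. Letting $s_1\to\infty$ along a subsequence gives a solution satisfying (4.6) on $[s_0,\infty)$.

This solution is unique among those with $\eta(s_0)=0$, $a^-(s_0)=0$ and $\mathcal N<\infty$. Indeed, the same estimate applies to a difference of two such solutions, because the terminal term $\lambda(s_1)^{-2\kappa}|a^+(s_1)|$ tends to zero. This defines $w=GF$. Uniqueness gives linearity and equivariance.

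By (4.6), $\|\nabla w\|\lesssim\lambda^{-3\kappa}[F]_0$. By (3.1),
$$\|f'(v)w\|\lesssim\lambda^{-2}\|\langle y\rangle^{1/2}q\|_{L^\infty}\|q\|_{L^3}\|W\|_{\mathfrak h}\lesssim\lambda^{\theta-2}[F]_0,$$
which is integrable in $t$. Duhamel's formula gives $\|w\|\lesssim\tau^{-\kappa}[F]_0$. This proves the $H^1$ bound.

*Step 3: derivatives.* Normalize $[F]_m=1$. The data $w(t_0)$ are bounded in every $H^k$. For scaled derivatives $D,D'$, (2.3) and Hölder's inequality give
$$\|(Dv)(D'v)g\|+\tau^{1/2}\|(Dv)(D'v)g\|_{H^1}\lessapprox\tau^{-1/2}\|g\|_{H^1}. \tag{4.7}$$
Suppose $\|\nabla^jw\|_{H^1}\lessapprox\tau^{-2\kappa-j/2}$ for $j<k$, where $1\le k\le m$. For $z=\partial^\alpha w$ with $|\alpha|=k$, we obtain
$$\|z\|\lessapprox\tau^{-2\kappa-(k-1)/2},\qquad\|\mathcal L_vz\|_{H^1}\lessapprox\tau^{-1-2\kappa-k/2}.$$
The right side of (1.3) is then $\lessapprox\tau^{-1-4\kappa-k}+\tau^{-1-2\kappa-k/2}\|\nabla z\|$. Also $|\langle f'(v)z,z\rangle|\lessapprox\tau^{-4\kappa-k}$. Integration from $t_0$ gives $\|\nabla z\|\lessapprox\tau^{-2\kappa-k/2}$, completing the induction. The bounds for time derivatives follow from the equation and (4.7). ∎

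### 4.3. Transverse perturbations grow at most polynomially

**Proposition 4.2.** *There is $C_0$ such that, for all $\mu_0\ge0$, $\epsilon>0$ and $t_*\le t'\le t''<0$, solutions of $\mathcal L_vw=\mu_0w$ satisfy*
$$\|w(t')\|\le C_\epsilon(\tau'/\tau'')^{C_0}(\tau'')^{-\epsilon}\|w(t'')\|,$$
*where $C_\epsilon$ is independent of $\mu_0$.*

*Proof.* Here $\widetilde F=\mu W$, where $\mu=\lambda^2\mu_0$ is nonincreasing. Put
$$\mathfrak n^2=\|\nabla W\|^2+(1+\mu)\|W\|^2,\qquad \underline b=\min_{[t',t'']}b.$$
The operator $\mathcal G+iL-(\lambda_s/\lambda)\Lambda$ is a real-linear multiplication whose coefficients are $O(b)$ in $W^{1,\infty}$. Fix a large constant $C_2$, and split $[t',t'']$ into at most three intervals.

*The range $\mu\ge C_2$.* The form $\langle(L+\mu)W,W\rangle$ is comparable to $\mathfrak n^2$. Its $s$-derivative is $O(b)\mathfrak n^2$, because $\mu_s=O(b\mu)$ and $\langle(L+\mu)W,\Lambda W\rangle=H(W)$.

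*The range $\mu\le\underline b^{10}$.* By (F1), $|a|^2+\langle L\eta,\eta\rangle$ is comparable to $|a|^2+\|\eta\|_{H^1}^2$. By (4.3), its logarithmic $s$-derivative is $O(b)$. It is comparable to $\mathfrak n^2$ up to a factor $b^{-6}$.

*The range $\underline b^{10}<\mu<C_2$.* We use only $|\frac d{ds}\mathfrak n^2|\lesssim\mathfrak n^2$. Since $\mu_s/\mu\le-b$, this interval has $s$-length at most
$$C\underline b^{-1}\log(1/\underline b)\lesssim(\log|\log\tau''|)^2.$$
The resulting growth factor is at most $C_\epsilon(\tau'')^{-\epsilon}$.

Finally, $\int b\,ds\lesssim1+\log(\tau'/\tau'')$. The claimed bound thus holds in the norm $\mathfrak n$, for propagation in either time direction. The flow preserves $\omega$, so the same bound holds in the dual norm. Interpolation between these two Fourier-weighted norms gives the $L^2$ bound. ∎

Let $\mathcal A\subset\mathbb R^N$ be an affine subspace of codimension two, let $T\ge0$, and put
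$$v^\flat(t,X)=v(t-T,\operatorname{dist}(X,\mathcal A)).$$
The real Fourier transform along $\mathcal A$, with kernel $\cos+\sin$, is unitary. It commutes with $f'(v^\flat)$ and diagonalizes the tangential Laplacian. Also $(\tau'+T)/(\tau+T)\le\tau'/\tau$ when $\tau\le\tau'$. Therefore, if $w(t'')=0$ and $t'-T\ge t_*$, Proposition 4.2 and Duhamel's formula give
$$
\|w(t')\|\le C_\epsilon\int_{t'}^{t''}(\tau'/\tau)^{C_0}\tau^{-\epsilon}\|\mathcal L_{v^\flat}w\|\,dt. \tag{4.8}
$$
The same estimate holds with $v^\flat$ replaced by $0$.

## 5. An approximate solution of infinite order

Choose a smooth $g:\mathbb R^N\to[0,1]$ whose zero set is $K$ and which equals $1$ outside a compact set. For $t_0\in[t_*,0)$, to be fixed below, put $T=\frac12|t_0|e^{-1/g}$. Then $T$ vanishes exactly on $K$, and uniformly in $t_0$,
$$|\partial^\alpha T|\le C_{\alpha,\epsilon}T^{1-\epsilon}\qquad(0<\epsilon<1). \tag{5.1}$$
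Define
$$\hat v(t,X)=\chi(d(X)/r_0)\,v\big(t-T(\sigma(X)),d(X)\big).$$

**Proposition 5.1.** *If $t_0$ is sufficiently close to $0$, there is a smooth function $U$ on $[t_0/2,0)\times\mathbb R^N$, supported in $\{d\le2r_0\}$, such that*
$$|\partial_t^j\partial^\alpha U|\lessapprox\tau^{-(1+2j+|\alpha|)/2},\qquad\|U-\hat v\|_{L^\infty\cap H^1}\lesssim\tau^{-3\kappa}. \tag{5.2}$$
*It extends smoothly to $t=0$ off $K$. The error $\mathrm{NLS}(U)$ and all its derivatives are $O(\tau^\infty)$.*

*Proof. Step 1: normal coordinates.* Let $\mathfrak F\subset\mathbb R^{3N}$ be the compact manifold of triples $p=(\sigma,n_1,n_2)$, where $\sigma\in\Sigma$ and $(n_1,n_2)$ is an orthonormal basis of the normal plane. Put
$$\Psi(x,p)=\sigma+x_1n_1+x_2n_2.$$
Functions on the tube correspond to functions of $(x,p)$ that are invariant under the simultaneous action of $O(2)$ on $x$ and $(n_1,n_2)$.

In local coordinates on $\Sigma$, let $Z_j$ be the vector field on $\mathfrak F$ that moves $\sigma$ in the $j$-th direction and transports the frame by the normal connection. The vectors $\Psi_*Z_j$ are orthogonal to $n_1,n_2$. Set $h_{jk}=\Psi_*Z_j\cdot\Psi_*Z_k$ and $J=(\det h)^{1/2}$. The Euclidean Laplacian becomes
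$$
\Delta_x+\mathbf a\cdot\nabla_x+\mathcal T,\qquad\mathbf a=\nabla_x\log J,\qquad\mathcal T=J^{-1}\sum_{j,k}Z_jJh^{jk}Z_k. \tag{5.3}
$$
These operators are globally defined and $O(2)$-invariant, and $\mathcal T$ differentiates only in $p$.

Cut off the coefficients outside $|x|\le3r_0$. Extend the coefficients and tangent vector fields smoothly to $p\in\mathbb R^{3N}$ with compact support, and average over $O(2)$. We may then regard $\mathcal T=\mathcal T(x,p,\partial_p)$ as a second-order operator on $\mathbb R^2\times\mathbb R^{3N}$. It restricts to the original operator for $p\in\mathfrak F$ and $|x|\le3r_0$.

Put $T(p)=T(\sigma)$. From now on, $\|\cdot\|_{(m)}$ also includes derivatives in $p$, each of order one and with no weight, and a supremum over $p$. Define
$$A=\mathbf a\cdot\nabla_x+\mathcal T\Big(x,p,\ \partial_p-\chi\big(\tfrac T{2\tau}\big)\nabla T\,\partial_t\Big).$$
By (5.1), the coefficient $\chi(T/2\tau)\nabla T$ and all its derivatives by $\tau\partial_t$ and $\partial_p$ are $\lessapprox\tau$. Hence
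$$\|Aw\|_{(m)}\lessapprox\tau^{-1/2}\|w\|_{(m+4)}.$$

We want to solve $\mathrm{NLS}(v+w)+A(v+w)=0$, where $\mathrm{NLS}$ acts in $(t,x)$. This equation reads $\mathcal L_vw=R(w)$, with
$$R(w)=-A(v+w)-\big(f(v+w)-f(v)-f'(v)w\big).$$
In two dimensions, $\|g\|_{L^\infty}\lesssim_\epsilon\|g\|_{H^1}^{1-\epsilon}\|g\|_{H^2}^\epsilon$, so $\|g\|_{L^\infty}\lessapprox\|g\|_{(1)}$. Together with (2.3), this gives, uniformly in $t_0$,
$$
\begin{aligned}
\|R(0)\|_{(m)}&\lessapprox\tau^{-1},\\
\|R(w)-R(w')\|_{(m)}&\lessapprox\tau^{-1/2}\big(1+\|w\|_{(m+4)}+\|w'\|_{(m+4)}\big)^2\|w-w'\|_{(m+4)}.
\end{aligned}\tag{5.4}
$$

*Step 2: smoothing.* We use smoothing operators in the manner of Nash. Choose real Schwartz functions $k_1,k_2,k_3$ on $\mathbb R,\mathbb R^2,\mathbb R^{3N}$, each with integral $1$ and all higher moments zero. Take $k_2,k_3$ radial and $k_1$ supported in $[0,\infty)$; such a $k_1$ exists by [Du]. Using $\vartheta=\tau^{-\kappa}$ as the time variable, define
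$$
Sw(\vartheta,x,p)=\int k_1(r)k_2(x')k_3(p')\,w\Big(\vartheta+r,\ x-\frac{\tau^{1/2}x'}\vartheta,\ p-\frac{p'}\vartheta\Big)\,dr\,dx'\,dp'.
$$
This operator preserves $O(2)$-invariance and has two properties, with constants independent of $t_0$.

- **(S1)** If $\|w\|_{(m)}\le\tau^{-c}$, then $\|Sw\|_{(m+l)}\lesssim\tau^{-c-l\kappa}$.
- **(S2)** If $\|w\|_{(m)}\lesssim_m\tau^{-c}$ for every $m$, then $\|w-Sw\|_{(m)}=O(\tau^\infty)$ for every $m$.

For (S1), note that $\tau\partial_t=\kappa\vartheta\partial_\vartheta$. Each additional scaled derivative can be placed on a kernel at the cost of a factor $\vartheta$. The weights at $\vartheta$ and $\vartheta+r$ differ by at most a power of $1+r$, which $k_1$ absorbs.

For (S2), apply Taylor's formula in $(r,x',p')$. All nonconstant monomials integrate to zero, and the remainder of order $n$ contributes $O(\vartheta^{-n}\tau^{-c})$. This proves the case $m=0$. The other cases follow by interpolation with (S1).

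*Step 3: a fixed point.* We solve
$$w=G\,R(Sw), \tag{5.5}$$
where $G$ acts for each fixed $p$. Consider the continuous $O(2)$-invariant maps $(t,p)\mapsto w\in H^1$ with $\sup_t\tau^{2\kappa}\|w\|_{(0)}\le1$.

On this ball, (S1) gives $\|Sw\|_{(4)}\lesssim\tau^{-6\kappa}$. By (5.4),
$$\|R(Sw)\|_{(0)}\lessapprox\tau^{-1}+\tau^{-1/2-18\kappa}.$$
By Proposition 4.1, the right side of (5.5) has norm $O(|t_0|^{\kappa/2})$ and Lipschitz constant $O(|t_0|^{1/4})$. Fix $t_0$ so that it is a contraction of the ball.

The fixed point satisfies
$$\|w\|_{(m)}\lessapprox\tau^{-2\kappa}\qquad\text{for every }m. \tag{5.6}$$
Indeed, if (5.6) holds for $m$, then $\|Sw\|_{(m+6)}\lessapprox\tau^{-8\kappa}$. Since $24\kappa<1/2$, (5.4) gives $\|R(Sw)\|_{(m+2)}\lessapprox\tau^{-1}$. We may therefore commute up to $m+1$ derivatives in $p$ with $G$. Proposition 4.1 then proves (5.6) for $m+1$.

By (S2) and (5.4), in every norm $\|\cdot\|_{(m)}$,
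$$\mathrm{NLS}(v+w)+A(v+w)=R(Sw)-R(w)=O(\tau^\infty). \tag{5.7}$$

For $t\in[t_0/2,0)$, define $U_0$ on $\{d<3r_0\}$ by
$$U_0(t,\Psi(x,p))=(v+w)(t-T(\sigma),x,p).$$
This is well defined by invariance. The shifted time has absolute value $\tau+T\ge T$, so the cutoff in $A$ equals $1$ near the points used. The chain rule, (5.3), (5.6) and (5.7) give
$$
|\partial_t^j\partial^\alpha U_0|\lesssim_\epsilon(\tau+T)^{-(1+2j+|\alpha|)/2-\epsilon},\qquad
\partial_t^j\partial^\alpha\mathrm{NLS}(U_0)=O((\tau+T)^\infty), \tag{5.8}
$$
where $T=T(\sigma(X))$. The contribution of $w$ to $U_0$ is $O(\tau^{-3\kappa})$ in $L^\infty\cap H^1$. By (2.3), we also have $d\,|U_0|^2\lessapprox\tau^{-1/2}$.

*Step 4: regularity off $\Sigma$.* We use a version of the iteration in [RS1, Zw]. Choose a real $\psi\in C_c^\infty(\{d<3r_0\})$ with $\psi=d^2$ on $\{d\le2r_0\}$. Then
$$(i\partial_t+\Delta)(\psi^{3n}U_0)=-f(\psi^nU_0)+[\Delta,\psi^{3n}]U_0+O(\tau^\infty).$$
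For $n\ge1$, the commutator term is a first-order operator with smooth coefficients applied to $\psi^nU_0$. The estimate $\|f(g)\|_{H^k}\lesssim\|g\|_{L^\infty}^2\|g\|_{H^k}$ therefore gives
$$\frac d{dt}\|\psi^{3n}U_0\|_{H^k}\lessapprox1+\|\psi^nU_0\|_{H^{k+1}}+\tau^{-1/2}\|\psi^nU_0\|_{H^k}. \tag{5.9}$$
Starting from (5.8), induction on $l$ yields
$$\|\psi^{3^l}U_0\|_{H^k}\lessapprox1+\tau^{(l-k-1)/2}\qquad\text{for all }k.$$
For $n=3^{k+1}$, the right side of (5.9) is integrable. Thus $\psi^{3n}U_0$ is bounded in $H^k$.

It follows that every spatial derivative of $U_0$ is $O(d^{-C})$ on $\{d\le2r_0\}$, with $C$ depending on the derivative. The equation gives the same conclusion for time derivatives. Put $\varrho=T+d$, which vanishes exactly on $K$. Combining these bounds with (5.8), we get
$$|\partial_t^j\partial^\alpha U_0|\lesssim(\tau+\varrho)^{-C_{j,\alpha}}. \tag{5.10}$$

*Step 5: removing the error off $K$.* Let $U_1=\chi(d/r_0)U_0$. By (5.10), it extends smoothly to $t=0$ off $K$. All derivatives of $\mathrm{NLS}(U_1)$ are $O((\tau+\varrho)^\infty)$. This follows from (5.8) where $d\le r_0$, and from boundedness where $d\ge r_0$.

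Let $\mathcal I$ be the Fréchet space of smooth functions supported in $\{d\le2r_0\}$ all of whose derivatives are $O(\varrho^\infty)$. We seek $U_2$ with $U_2(0)=0$ such that
$$\mathrm{NLS}(U_1+U_2)=\mathrm{NLS}(U_1)+i\partial_tU_2+\Delta U_2+f(U_1+U_2)-f(U_1)$$
has zero Taylor series at $t=0$ off $K$. This condition determines the coefficients $\partial_t^jU_2(0)$ recursively. They belong to $\mathcal I$, because each term in the recursion contains a factor in $\mathcal I$, while the other factors obey (5.10).

Borel's lemma gives $U_2\in C^\infty([t_0/2,0];\mathcal I)$ with these coefficients. Put $U=U_1+U_2$. All derivatives of $\mathrm{NLS}(U)$ are bounded, and they vanish at $t=0$ off $K$. By Taylor's formula they are uniformly $O(\tau^\infty)$ off $K$, and hence everywhere by continuity. Since $U_2$ has bounded derivatives, (5.2) follows from Step 3. ∎

## 6. The exact solution

We first transfer (4.8) to the curved setting.

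**Lemma 6.1.** *For $t'<t''<0$ close to $0$, every smooth $H^\infty$-valued $w$ with $w(t'')=0$ satisfies*
$$
\|w(t')\|\le C_\epsilon\int_{t'}^{t''}\Big(\frac{\tau'}\tau\Big)^{C_0}\tau^{-\epsilon}\Big(\|\mathcal L_Uw\|+(\tau')^{2/3}\tau^{-3/2}\big(\|w\|+\tau^{1/2}\|\nabla w\|\big)\Big)dt.
$$

*Proof.* Put $\ell=(\tau')^{1/3}$. Take a time-independent partition $\sum_\nu\chi_\nu^2=1$ of $\mathbb R^N$, with $|\nabla^j\chi_\nu|\lesssim\ell^{-j}$. Let the supports lie in balls $B_\nu$ of radius $C\ell$ with bounded overlap.

If $B_\nu\not\subset\{d<r_0\}$, set $v_\nu=0$. On such a ball, $|U|\lessapprox\tau^{-1/4}$ by (2.3) and (5.2).

Otherwise, let $\sigma_\nu$ be the projection onto $\Sigma$ of the centre of $B_\nu$. Let $\mathcal A_\nu$ be the affine tangent space at $\sigma_\nu$, and set
$$v_\nu=v(t-T(\sigma_\nu),\operatorname{dist}(X,\mathcal A_\nu)).$$
On $B_\nu$ we have $|\sigma(X)-\sigma_\nu|\lesssim\ell$. Within distance $C\ell$ of $\sigma_\nu$, each of $\Sigma$ and $\mathcal A_\nu$ lies within $O(\ell^2)$ of the other. Hence $|d(X)-\operatorname{dist}(X,\mathcal A_\nu)|\lesssim\ell^2$ on $B_\nu$.

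In both cases, (2.3), (5.1) and (5.2) give, on $B_\nu$ and for $\tau\le\tau'$,
$$|U-v_\nu|\lessapprox\ell^2\tau^{-1}+\ell\tau^{-1/2}+\tau^{-1/4}\lesssim(\tau')^{2/3}\tau^{-1}.$$
Thus $|f'(U)-f'(v_\nu)|\lessapprox(\tau')^{2/3}\tau^{-3/2}$ there. Now
$$\mathcal L_{v_\nu}(\chi_\nu w)=\chi_\nu\mathcal L_Uw+[\Delta,\chi_\nu]w+(f'(v_\nu)-f'(U))\chi_\nu w.$$
For the commutator, use $\ell^{-2}+\ell^{-1}\tau^{-1/2}\lesssim(\tau')^{2/3}\tau^{-3/2}$. Apply (4.8) to each $\chi_\nu w$, and sum in $\ell^2$ by Minkowski's inequality. ∎

**Proposition 6.2.** *There are $t_1<0$ and a solution $u\in C^\infty([t_1,0);\mathcal S)$ of (1.1) with $u-U=O_{\mathcal S}(\tau^\infty)$.*

*Proof.* We use the backward compactness method of [Me]. Let $t_n\uparrow0$ for $n\ge2$, and let $u_n$ solve (1.1) with $u_n(t_n)=U(t_n)$. Then $w=u_n-U$ satisfies
$$\mathcal L_Uw=F:=-\mathrm{NLS}(U)-\big(f(U+w)-f(U)-f'(U)w\big),\qquad w(t_n)=0.$$
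Put $|w|_k=\sum_{j\le k}\tau^{j/2}\|\nabla^jw\|$. Fix an integer $k>N/2$ and a number $M>C_0+k+N$. Suppose that, on an interval ending at $t_n$,
$$|w|_k\le\tau^M. \tag{6.1}$$
All constants below are independent of $n$.

The scaled algebra inequality $|gh|_k\lesssim\tau^{-N/4}|g|_k|h|_k$ and (5.2) give $|F|_k\lesssim\tau^M$. Lemma 6.1 then yields $|w|_0\lessapprox\tau^{M+1/6}$. By interpolation,
$$|w|_{k-1}\lessapprox\tau^{M+1/(6k)}.$$

Apply (1.3) to $z=\partial^\alpha w$, where $|\alpha|=k-1$. By (5.2), its right side has absolute value
$$\lessapprox\tau^{-k-1}|w|_k\big(|w|_{k-1}+\tau|F|_k\big)\lessapprox\tau^{2M-k-1+1/(6k)}.$$
Also $|\langle f'(U)z,z\rangle|\lessapprox\tau^{-k}|w|_{k-1}^2$. Integrating backwards from $t_n$ gives
$$|w|_k\lessapprox\tau^{M+1/(12k)}.$$
This strictly improves (6.1) for $t\ge t(k,M)$, where $t(k,M)<0$ is independent of $n$. By continuity and local well-posedness in $H^k$, the solution $u_n$ exists and satisfies (6.1) on $[t(k,M),t_n]$.

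Fix one pair $(k_0,M_0)$ and put $t_1=t(k_0,M_0)$. For any other pair, persistence of regularity gives uniform $H^k$ bounds on the remaining interval $[t_1,t(k,M)]$. Thus $w=O(\tau^\infty)$ in every $H^k$ on $[t_1,t_n]$, uniformly in $n$.

The function $(i\partial_t+\Delta)w+f(w)$ is supported in $\{d\le2r_0\}$ and is $O(\tau^\infty)$ in every $H^k$. Consequently,
$$\Big|\frac d{dt}\|X^\alpha w\|_{H^k}\Big|\lesssim\|w\|_{H^k}^2\|X^\alpha w\|_{H^k}+\sum_{|\alpha'|<|\alpha|}\|X^{\alpha'}w\|_{H^{k+1}}+O(\tau^\infty).$$
Induction on $|\alpha|$ gives $w=O_{\mathcal S}(\tau^\infty)$. The equation gives the same bounds for time derivatives. By Arzelà–Ascoli, a subsequence of $u_n$ converges in $\mathcal S$, locally uniformly on $[t_1,0)$, to the required solution. ∎

## 7. Proof of the Theorem

Let $u$ be given by Proposition 6.2, and let $\lambda,\gamma$ be the parameters of $v$.

**(a)** All derivatives of $u-U$ are $O(\tau^\infty)$, and $U$ extends smoothly to $t=0$ off $K$.

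**(b)** By (5.2),
$$\|u-\hat v\|_{L^\infty\cap H^1}\lesssim\tau^{-3\kappa}. \tag{7.1}$$
It therefore suffices to consider $\hat v$. Let $X=\sigma+\lambda Y$, with $\sigma\in K$ and $Y$ bounded. Then $d(X)=\lambda|\pi_\sigma Y|+O(\lambda^2)$. Since $T$ vanishes to infinite order on $K$, we also have $T(\sigma(X))=O(\lambda^\infty)$. The convergence of the profile follows from (2.3) and the uniform convergence $q\to Q$.

Since $\lambda$ decreases to $0$ and $\|q\|_{L^\infty}\to Q(0)$,
$$\limsup_{t\uparrow0}\ \sup_{0\le T\le|t_0|/2}\lambda(t)\|v(t-T)\|_{L^\infty}\le Q(0).$$
This proves the assertion about $\|u\|_{L^\infty}$.

**(c)** From (2.3), (5.1) and (5.3), we have $\|\mathrm{NLS}(\hat v)\|\lessapprox\tau^{-1/2}$ and $\|\hat v\|_{L^4}^2\lessapprox\tau^{-1/2}$. With (7.1), this gives
$$\|(i\partial_t+\Delta)(u-\hat v)\|\lessapprox\tau^{-1/2-3\kappa}.$$
The right side is integrable, so $u-\hat v$ converges in $L^2$.

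Now consider
$$\hat v-\mathbf 1_{\{d<r_0,\ \sigma\in K\}}\lambda^{-1}Q(d/\lambda)e^{i\gamma}.$$
Its $L^2$ norm on each normal disc is uniformly bounded. It converges in $L^2$ on each disc, by (F3) if $\sigma\in K$ and because $T(\sigma)>0$ otherwise. Dominated convergence gives convergence in $L^2(\mathbb R^N)$. The concentrating term tends to zero pointwise off $\Sigma$, so the limit in (c) is $u(0)$.

The concentrating term also tends weakly to zero in $L^2$. The volume density in normal coordinates equals $1$ on $\Sigma$, so its squared modulus tends to $\|Q\|^2\mathcal H^{N-2}|_K$. This proves the convergence of the mass density.

Finally, $\lambda\|\nabla(u-\hat v)\|\to0$ by (7.1), and the tangential gradient of $\hat v$ is $\lessapprox1$ in $L^2$. On each normal disc, $\lambda(t)^2\int|\nabla_x\hat v|^2$, taken with the volume density, is uniformly bounded. It tends to $\|\nabla Q\|^2=\|Q\|^2$ if $\sigma\in K$, and to $0$ otherwise. Dominated convergence gives
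$$\lambda^2\|\nabla u\|^2\to\|Q\|^2\,\mathcal H^{N-2}(K).\qquad∎$$
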